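\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp Schatten bounds for Toeplitz operators]{Sharp Schatten bounds for Toeplitz operators on generalized Bergman spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the space of holomorphic functions on the unit ball of $\mathbb{C}^d$ with reproducing kernel $(1-z\cdot\bar w)^{-\lambda}$, where $0<\lambda<d$, and Toeplitz operators $T_u$ on it whose symbols live on the sphere. Let $p=d/(d-\lambda)$. We prove that $\|T_u\|_q\le\|T_1\|_q\|u\|_{L^p}$ for every Schatten exponent $q>p$, and that for finite $q$ the only extremals are the M\"obius transforms of constants. The ranges of $p$ and $q$ are optimal. The case $q=2$ is Frank and Lieb's sharp Hardy--Littlewood--Sobolev inequality on the Heisenberg group, and the case $q=\infty$ is the contractive embedding into the critical Hardy space. By duality, we obtain the sharp Sobolev inequality for orthonormal systems in these spaces.
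\end{abstract}

\maketitle

\section{Introduction}

\subsection{Generalized Bergman spaces}

Write $\mathbb{B}^d$ for the open unit ball of $\mathbb{C}^d$, $d\ge1$, write $S$ for its boundary, and give $S$ the rotation-invariant probability measure $\sigma$. For $\lambda>0$, the \textbf{generalized Bergman space} $H_\lambda=H(\mathbb{B}^d,\lambda)$ is the Hilbert space with reproducing kernel $(1-z\cdot\bar w)^{-\lambda}$. The monomials are an orthogonal basis, with
\[
\|z^m\|_\lambda^2=\frac{m!}{(\lambda)_{|m|}},\qquad (\lambda)_k=\lambda(\lambda+1)\cdots(\lambda+k-1);
\]
see \cite{CH}. (Our inner products are conjugate-linear in the first factor.) The values $\lambda>d$ give the weighted Bergman spaces, $\lambda=d$ gives the Hardy space $H_d\subset L^2(S,\sigma)$, and $\lambda=1$ gives the Drury--Arveson space. From now on we assume $0<\lambda<d$ and put
\[
\delta=d-\lambda,\qquad p=d/\delta.
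\]

Let $\mathcal{P}_k$ be the space of homogeneous polynomials of degree $k$, let $d_k=(d)_k/k!$ be its dimension, and let $N$ be the number operator, which equals $k$ on $\mathcal{P}_k$. For $f\in\mathcal{P}_k$ we have
\[
\|f\|_d^2=\omega_k\|f\|_\lambda^2,\qquad \omega_k=\frac{(\lambda)_k}{(d)_k}\asymp(k+1)^{-\delta}.
\]
Thus $H_\lambda\subset H_d$. Every nonzero $f\in H_\lambda$ therefore has boundary values, which are nonzero almost everywhere \cite[Ch.~5]{Ru}. The operators $M_l$ of multiplication by $z_l$ are bounded on $H_\lambda$, and a computation on monomials gives
\begin{equation}\label{MM}
\sum_{l=1}^dM_l^*M_l=\frac{N+d}{N+\lambda}.
\end{equation}

\subsection{Toeplitz operators}

Since $H_\lambda$ is not a holomorphic $L^2$ space, Toeplitz operators on it have to be defined through their matrix entries. For a symbol $\phi$ on the ball with enough decay, Chailuek and Hall \cite{CH} set
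\begin{equation}\label{ball}
\langle f,T^{\mathbb{B}}_\phi g\rangle_\lambda=c_\lambda\int_{\mathbb{B}^d}\bar f\phi g\,(1-|z|^2)^\lambda\,d\tau,\qquad c_\lambda=\frac{\Gamma(\lambda)}{\pi^d\,\Gamma(\lambda-d)},
\end{equation}
where $d\tau=(1-|z|^2)^{-d-1}dz$. They showed that this operator is Hilbert--Schmidt if $\phi\in L^1(\tau)$, or if $\phi\in L^2(\tau)$ and $\lambda>d/2$. Their construction for smooth symbols was carried over to strictly pseudoconvex domains in \cite{BEY}.

If the measure in (\ref{ball}) is allowed to concentrate on the sphere, we arrive at the \textbf{Toeplitz operator with boundary symbol} $u$, given by
\begin{equation}\label{def}
\langle f,T_ug\rangle_\lambda=\int_S\bar fug\,d\sigma .
\end{equation}
On the Hardy space, this formula gives the classical Toeplitz operators, which are compact only if they vanish. For $\lambda<d$, the operator $T_1$ equals $\omega_k$ on $\mathcal{P}_k$, and so belongs to the Schatten class $\mathcal{S}_q$ exactly when $q>p$. Our main result (Theorem~\ref{main}) is that
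\begin{equation}\label{intro}
\|T_u\|_q\le\|T_1\|_q\,\|u\|_{L^p(S)},\qquad p<q\le\infty,
\end{equation}
together with the classification of the extremals for finite $q$. Both sides of (\ref{intro}) are invariant under the automorphisms of the ball.

Two values of $q$ have been studied before. The value $q=2$ is allowed precisely when $\lambda<d/2$, a range not covered by the $L^2$ theorem of \cite{CH}. In that case, (\ref{intro}) is the sharp Hardy--Littlewood--Sobolev inequality on the CR sphere, due to Lieb \cite{L1} for $d=1$ and to Frank and Lieb \cite{FL1} for $d\ge2$. For $q=\infty$, (\ref{intro}) says that $H_\lambda$ embeds contractively in the Hardy space $H^{2d/\lambda}$. When $d/\lambda$ is an integer, this follows from Burbea's product inequality \cite{Bu}. For $d=1$, it was proved by Llinares \cite{Ll}, building on work of Kulikov \cite{Ku}; see also \cite{Ka} for related inequalities on the ball. To our knowledge, (\ref{intro}) is new for every other value of $q$, even for the disk.

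We follow the second-variation strategy of \cite{FL1}, which reduces the problem to a lower bound for a Hessian. When $q=2$, the Hessian is a fixed quadratic form, and Frank and Lieb diagonalize it by spherical harmonics. For other $q$, it depends on the unknown eigenvectors of $T_u$. Most of the paper is devoted to overcoming this difficulty. After some preliminaries in Section~\ref{basic}, we establish:
\begin{itemize}
\item The positivity of the Taylor coefficients of certain quotients of hypergeometric type (Section~\ref{series}).
\item The lower bound for the Hessian, by means of the Golden--Thompson inequality and the data processing inequality of quantum information theory (Section~\ref{trace}).
\item The sharp bound (\ref{intro}) and its consequences (Section~\ref{sharp}).
\end{itemize}

\section{Toeplitz operators with symbols on the sphere}\label{basic}

In this section, we record how $T_u$ transforms under automorphisms, and we prove a non-invariant estimate that supplies compactness. The Schatten norm of an operator and the $L^q(S,\sigma)$ norm of a function are both written $\|\cdot\|_q$. Standard facts about Schatten norms may be found in \cite{Bh,Si}. We will twice use the Araki--Lieb--Thirring inequality \cite{Ar}: for positive operators $A$ and $B$,
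\begin{equation}\label{ALT}
\tr(B^{1/2}AB^{1/2})^{rs}\le\tr(B^{r/2}A^rB^{r/2})^s,\qquad r\ge1,\ s>0.
\end{equation}

For $u\in L^1(S)$, we say that $T_u$ exists if some bounded operator satisfies (\ref{def}) for all polynomials $f$ and $g$. Suppose $T_{|u|}$ exists. By Fatou's lemma, the restriction map $R:H_\lambda\to L^2(S,|u|\,d\sigma)$ is then bounded. Hence $T_u$ exists and (\ref{def}) holds for all $f,g\in H_\lambda$. Moreover, $T_{|u|}=R^*R$ and $T_u=R^*(u/|u|)R$, so H\"older's inequality gives
\begin{equation}\label{abs}
\|T_u\|_q\le\|T_{|u|}\|_q.
\end{equation}

It is sometimes convenient to work in the Hardy space. Let $W$ equal $\omega_k^{1/2}$ on $\mathcal{P}_k$, so that $W:H_d\to H_\lambda$ is unitary. Let $\widetilde T_u$ denote the form $\int\bar fug\,d\sigma$ on the polynomials in $H_d$. Then
\begin{equation}\label{hardy}
T_u\text{ on }H_\lambda\text{ is unitarily equivalent to }W\widetilde T_uW\text{ on }H_d.
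\end{equation}

For $w\in\mathbb{B}^d$, let $\varphi_w$ be the standard involutive automorphism exchanging $0$ and $w$, and put
\[
k_w(z)=\frac{(1-|w|^2)^{1/2}}{1-z\cdot\bar w},\qquad J_w=|k_w|^2,\qquad u_w=J_w^\delta\cdot(u\circ\varphi_w).
\]

\begin{lemma}\label{cov}
If $T_{|u|}$ exists, then $T_{u_w}$ is unitarily equivalent to $T_u$, and $T_{u\circ\varphi_w}$ is unitarily equivalent to $T_{uJ_w^\delta}$. For $1\le r<\infty$ we have
\begin{equation}\label{norms}
\|u_w\|_r^r=\int_S|u|^rJ_w^{d-\delta r}\,d\sigma,\qquad\|u\circ\varphi_w\|_r^r=\int_S|u|^rJ_w^d\,d\sigma.
\end{equation}
In particular, $\|u_w\|_p=\|u\|_p$.
\end{lemma}

\begin{proof}
We use the identities \cite[Ch.~2--3]{Ru}
\[
1-\varphi_w(z)\cdot\overline{\varphi_w(z')}=k_w(z)\overline{k_w(z')}(1-z\cdot\bar z'),\qquad\int_SF\circ\varphi_w\,d\sigma=\int_SFJ_w^d\,d\sigma,
\]
and $J_w\circ\varphi_w=1/J_w$. The first shows that $U_wf=k_w^\lambda\cdot(f\circ\varphi_w)$ is unitary on $H_\lambda$. The other two give $U_w^*T_uU_w=T_{u_w}$, as well as (\ref{norms}) and $(uJ_w^\delta)_w=u\circ\varphi_w$.
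\end{proof}

\begin{lemma}\label{exist}
Let $p<r\le q<\infty$. Then $T_u\in\mathcal{S}_q$ for all $u\in L^r(S)$, and the supremum of $\|T_u\|_q$ over $u\ge0$ with $\|u\|_r=1$ is finite and is attained.
\end{lemma}

\begin{proof}
By (\ref{abs}), we may assume $u\ge0$. Let $B$ be the operator on $L^2(S)$ that equals $\omega_k$ on $\mathcal{P}_k$ for $n\le k\le n'$ and vanishes on the orthogonal complement of these spaces. The squared moduli of an orthonormal basis of $\mathcal{P}_k\subset L^2(S)$ add up to the constant $d_k$. Hence (\ref{ALT}) gives
\[
\tr(B^{1/2}uB^{1/2})^r\le\tr B^{r/2}u^rB^{r/2}=\|u\|_r^r\sum_{k=n}^{n'}d_k\omega_k^r,
\]
first for bounded $u$ and then in general. Let $n'\to\infty$ and use (\ref{hardy}). If $\Pi_n$ is the projection onto the degrees $k\ge n$, we find that $T_u$ exists and
\[
\|\Pi_nT_u\Pi_n\|_r\le\varepsilon_n\|u\|_r,\qquad\varepsilon_n^r=\sum_{k\ge n}d_k\omega_k^r\to0.
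\]
Writing $T_u=R^*R$, we conclude that
\[
\|T_u-(I-\Pi_n)T_u(I-\Pi_n)\|_r\le2\|R\|_{2r}\|R\Pi_n\|_{2r}\le2(\varepsilon_0\varepsilon_n)^{1/2}\|u\|_r.
\]
Thus weak convergence of non-negative symbols in $L^r$ implies convergence of the operators in $\mathcal{S}_r$, and hence in $\mathcal{S}_q$. A weak limit of a maximizing sequence is therefore a maximizer.
\end{proof}

\section{Quotients of hypergeometric series}\label{series}

In this section, we prove a fact about power series that will be needed in Section~\ref{trace}. For $q\ge1$ and $0\le\theta\le1$, put
\begin{equation}\label{pi}
\pi_k=d_k\omega_k^q,\qquad\pi_k^\theta=\pi_k\left(\frac{k+\lambda}{k+\lambda+\theta\delta}\right)^q.
\end{equation}

\begin{proposition}\label{pos}
The power series $\bigl(\sum_k\pi_k^\theta y^k\bigr)\big/\bigl(\sum_k\pi_ky^k\bigr)$ has non-negative coefficients. In other words, $\pi^\theta$ is the convolution $\kappa*\pi$ of $\pi$ with a non-negative sequence $\kappa$.
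\end{proposition}

The argument is in the spirit of Gauss's continued fraction for quotients of contiguous hypergeometric functions. Because $q$ is not an integer in general, we work with a larger class of series, in which the parameters can be moved continuously.

\begin{proof}
Call a bounded measurable function $h$ on $\mathbb{R}$ \emph{admissible, with threshold} $a>0$, if $h=0$ on $(-\infty,a)$, $h\ge1$ on $[a,\infty)$, and $h(x)=1$ for all large $x$. For such $h$ and integers $k\ge0$, define
\[
\rho_h(k)=(k+L)\exp\left(-\int_0^L\frac{h(x)}{k+x}\,dx\right),\qquad f_k(h)=\frac{\rho_h(0)\cdots\rho_h(k-1)}{k!}.
\]
Here $L$ is large, and $\rho_h$ does not depend on it. For $\alpha\ge a$, we introduce the formal power series
\[
F_h(y)=\sum_kf_k(h)y^k,\qquad R_{h,\alpha}(y)=\frac1{F_h(y)}\sum_k\frac k{k+\alpha}f_k(h)y^k.
\]

Fix $h$ and $\alpha\ge a$. The function $g=h-1_{[\alpha+1,\infty)}$ is non-negative and has compact support in $[a,\infty)$. For $s\ge a$, let
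\[
g_s=g\,1_{(-\infty,s)},\qquad h_s(x)=h(x)-g_s(x)+g_s(x-1),
\]
so that $h_a=h$. For $x\ge s$ we have $h_s(x)\ge h(x)\ge1$, while
\begin{equation}\label{hs}
h_s(x)=h(x-1)+1_{[\alpha+1,\alpha+2)}(x)\qquad\text{for }x<s.
\end{equation}
It follows that $h_s$ is admissible, with threshold $\min(s,a+1)$. This threshold is at most $s$, so $R_{h_s,s}$ is one of the series under consideration.

From the definitions,
\[
\frac{\rho_{h_s}(k)}{\rho_h(k)}=\exp\int_a^sg(x)\left(\frac1{k+x}-\frac1{k+1+x}\right)dx,
\]
and therefore
\begin{equation}\label{fk}
f_k(h_s)=f_k(h)\exp\int_a^s\frac{g(x)}x\,\frac k{k+x}\,dx.
\end{equation}
Each coefficient of $\log F_{h_s}$ is thus locally Lipschitz in $s$. Differentiating and integrating back gives, coefficient by coefficient,
\begin{equation}\label{rec1}
\frac{F_{h_s}}{F_h}=\exp\int_a^s\frac{g(x)}x\,R_{h_x,x}\,dx.
\end{equation}

If $s$ is large, then the formula in (\ref{hs}) holds for all $x$. In that case,
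\[
\rho_{h_s}(k)=\rho_h(k+1)\frac{k+1+\alpha}{k+2+\alpha},\qquad f_k(h_s)=\frac{1+\alpha}{\rho_h(0)}\,\frac{k+1}{k+1+\alpha}\,f_{k+1}(h),
\]
which says that
\begin{equation}\label{rec2}
R_{h,\alpha}=\frac{\rho_h(0)}{1+\alpha}\,y\,\frac{F_{h_s}}{F_h}\qquad(s\text{ large}).
\end{equation}

Every $R_{h,\alpha}$ has constant term zero. Suppose that, for all admissible $h$ and all $\alpha$ at or above the threshold of $h$, the coefficients of $R_{h,\alpha}$ of order at most $n$ are non-negative. By (\ref{rec1}), the same is true of every quotient $F_{h_s}/F_h$. By (\ref{rec2}), the hypothesis then holds with $n+1$ in place of $n$. By induction, all the coefficients of all these series are non-negative.

Finally, take $h=q\,1_{[\lambda,d)}+1_{[d,\infty)}$, $\alpha=d$, and $s=\lambda+\theta\delta$. Then $\rho_h(k)=(k+d)\bigl(\frac{k+\lambda}{k+d}\bigr)^q$, so that $f_k(h)=\pi_k$. Since $g=q$ on $[\lambda,s)$, formula (\ref{fk}) gives $f_k(h_s)=(s/\lambda)^q\pi_k^\theta$.
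\end{proof}

\section{A trace inequality}\label{trace}

Throughout this section, $p<q<\infty$, the symbol $u\ge0$ is not identically zero, and $T=T_u$ belongs to $\mathcal{S}_q$. Since nonzero elements of $H_\lambda$ are nonzero almost everywhere on $S$, the operator $T$ is injective. Choose an orthonormal basis $e_1,e_2,\dots$ of $H_\lambda$ with $Te_j=t_je_j$, $t_j>0$, and define
\[
\nu_{ij}=\frac1{t_it_j}\sum_{l=1}^d\left|\int_S\bar e_i\zeta_le_j\,u\,d\sigma\right|^2,\qquad\Delta_{ij}=\frac{t_i^{q-1}-t_j^{q-1}}{t_i-t_j}.
\]
Here $\zeta$ is the variable on $S$, and $\Delta_{ij}=(q-1)t_i^{q-2}$ if $t_i=t_j$. The quantity
\[
Q(u)=\sum_{i,j}t_it_j\Delta_{ij}\nu_{ij}
\]
does not depend on the choice of basis. Up to a constant, it is the Hessian of $\tr T_u^q$ summed over the directions $\zeta_lu$.

\begin{theorem}\label{key}
We have
\[
Q(u)\ge\frac\lambda\delta\,\tr T_u^q,
\]
and equality can hold only if $u$ is constant.
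\end{theorem}

The proof has two steps, both of which are exact when $u$ is constant. We first bound $Q(u)$ from below by Schatten norms of $T$ with weights depending on $N$, and we then remove the weights. The weights are
\[
G_\theta=\frac{N+\lambda}{N+\lambda+\theta\delta},\qquad0\le\theta\le1.
\]

\begin{lemma}\label{GT}
We have
\[
Q(u)\ge(q-1)\int_0^1\tr\bigl(G_\theta^{1/2}TG_\theta^{1/2}\bigr)^q\,d\theta,
\]
and equality can hold only if $u$ is constant.
\end{lemma}

This comes from the Golden--Thompson inequality \cite[Ch.~8]{Si}. We need that inequality in the presence of an isometry, and we need its equality case, so we reproduce the usual argument in our setting.

\begin{proof}
Let $\mathcal{K}$ be the closure of $H_\lambda$ in $L^2(S,u\,d\sigma)$. The functions $t_j^{-1/2}e_j$ are an orthonormal basis of $\mathcal{K}$. Let $D$ be the self-adjoint operator on $\mathcal{K}$ having these as eigenvectors, with eigenvalues $\mu_j=1/t_j$. The quadratic form of $D$ is $\|f\|_\lambda^2$, with domain $H_\lambda$. Since $|\zeta|=1$ on $S$, the map $Vf=(\zeta_1f,\dots,\zeta_df)$ is an isometry from $\mathcal{K}$ into $\mathcal{K}^d$.

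Fix $\beta>0$ and $0<\theta<1$, and consider the positive trace-class operators
\[
X=Ve^{-\beta(1-\theta)D}V^*,\qquad Y=e^{-\beta\theta D}\oplus\cdots\oplus e^{-\beta\theta D}
\]
on $\mathcal{K}^d$. Put $\gamma_n=\tr(X^{1/2n}Y^{1/n}X^{1/2n})^n$. Then
\[
\gamma_1=\sum_{i,j}\nu_{ij}e^{-\beta(\theta\mu_i+(1-\theta)\mu_j)},\qquad\gamma_1-\gamma_2=\tfrac12\bigl\|[X^{1/2},Y^{1/2}]\bigr\|_2^2,
\]
and $\gamma_2\ge\gamma_n$ for $n\ge2$, by (\ref{ALT}).

To bound $\gamma_n$ from below, note that $\gamma_n=\tr L_n^n$, where
\[
L_n=e^{-\beta(1-\theta)D/2n}\,V^*Y^{1/n}V\,e^{-\beta(1-\theta)D/2n}.
\]
For $f\in H_\lambda$, let $f_n=e^{-\beta(1-\theta)D/2n}f$. Two applications of $e^{-x}\ge1-x$ give
\[
\langle f,L_nf\rangle_{\mathcal{K}}\ge\|f\|_{\mathcal{K}}^2-\frac\beta n\left[(1-\theta)\|f\|_\lambda^2+\theta\sum_l\|M_lf_n\|_\lambda^2\right].
\]
Now, $f_n\to f$ in $H_\lambda$. By (\ref{MM}), the expression in brackets tends to $\langle f,G_\theta^{-1}f\rangle_\lambda$, uniformly on bounded subsets of any finite-dimensional subspace.

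Let $t_1(\theta)\ge t_2(\theta)\ge\cdots$ be the eigenvalues of $G_\theta^{1/2}TG_\theta^{1/2}$. Applying $G_\theta^{1/2}$ to the span of the first $j$ eigenvectors gives a $j$-dimensional space on which
\[
\langle f,G_\theta^{-1}f\rangle_\lambda\le t_j(\theta)^{-1}\|f\|_{\mathcal{K}}^2.
\]
By the min--max principle, the $j$th eigenvalue of $L_n$ is at least $1-\frac\beta n\bigl(t_j(\theta)^{-1}+o(1)\bigr)$. Fatou's lemma then gives $\liminf\gamma_n\ge\sum_je^{-\beta/t_j(\theta)}$. Altogether,
\begin{equation}\label{heat}
\sum_{i,j}\nu_{ij}e^{-\beta(\theta\mu_i+(1-\theta)\mu_j)}\ge\sum_je^{-\beta/t_j(\theta)}+\tfrac12\bigl\|[X^{1/2},Y^{1/2}]\bigr\|_2^2.
\end{equation}
Multiply (\ref{heat}) by $(q-1)\beta^{q-1}/\Gamma(q)$ and integrate over $\beta$ and $\theta$. Since
\[
(q-1)\int_0^1(\theta\mu_i+(1-\theta)\mu_j)^{-q}\,d\theta=t_it_j\Delta_{ij},
\]
we obtain the stated inequality. Its right-hand side is finite, because $G_\theta\le I$.

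Suppose that equality holds. Then $X$ and $Y$ commute for some $\beta$ and $\theta$. Each space $V\ker(D-\mu_j)$ is a finite-dimensional eigenspace of $X$, and so is invariant under $Y$. We may therefore choose the basis so that every $Ve_j$ is an eigenvector of $Y$. This means that
\[
TM_le_j=t_j'M_le_j,\qquad l=1,\dots,d,
\]
for some $t_j'>0$. By (\ref{def}), we have $\sum_lM_l^*TM_l=T$, and so (\ref{MM}) gives
\[
t_je_j=t_j'\,\frac{N+d}{N+\lambda}\,e_j.
\]
It follows that $e_j\in\mathcal{P}_k$ for some $k$, and that $t_j'=t_j\omega_{k+1}/\omega_k$. Thus each $\mathcal{P}_k$ is spanned by basis vectors, and by induction on $k$ there is a constant $c$ with $T=c\,\omega_k$ on $\mathcal{P}_k$. Hence $u-c$ annihilates all polynomials in $\zeta$ and $\bar\zeta$, so $u=c$.
\end{proof}

We turn to the second step. For a finitely supported sequence $b\ge0$, let $\varrho_b$ be the operator on $H_d$ that equals $b_k/d_k$ on $\mathcal{P}_k$, and set
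\[
\Theta(b)=\tr\bigl(\varrho_b^{1/2q}\,\widetilde T_u\,\varrho_b^{1/2q}\bigr)^q.
\]
This function is homogeneous of degree one. It is also increasing in $b$: after compressing to the polynomials of sufficiently large degree, it equals $\tr(\widetilde T_u^{1/2}\varrho_b^{1/q}\widetilde T_u^{1/2})^q$. For an arbitrary sequence $b\ge0$, we define $\Theta(b)$ as the supremum over its truncations. By (\ref{hardy}) and (\ref{pi}),
\begin{equation}\label{theta}
\Theta(\pi)=\tr T^q,\qquad\Theta(\pi^\theta)=\tr\bigl(G_\theta^{1/2}TG_\theta^{1/2}\bigr)^q.
\end{equation}

\begin{lemma}\label{DPI}
For all summable non-negative sequences $b$ and $\kappa$,
\[
\Theta(\kappa*b)\ge\Bigl(\sum_k\kappa_k\Bigr)\Theta(b).
\]
\end{lemma}

The lemma is an instance of the data processing inequality for sandwiched R\'enyi divergences \cite{Be,FL2}, applied to a channel that fixes all Toeplitz operators on the Hardy space. The interpolation argument below is Beigi's \cite{Be}.

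\begin{proof}
By monotonicity and homogeneity, we may assume that both sequences are finitely supported and that $\sum\kappa_k=1$. Let $\varrho=\varrho_b$ and $\varrho'=\varrho_{\kappa*b}$, and let $\mathcal{V},\mathcal{V}'\subset H_d$ be their ranges. For each multi-index $m$, let $Z_m:\mathcal{V}\to\mathcal{V}'$ be multiplication by $(\kappa_{|m|}|m|!/m!)^{1/2}z^m$. The squared moduli of these functions add up to $1$ on $S$. Hence the completely positive map
\[
\Psi(A)=\sum_mZ_m^*AZ_m
\]
is unital, and it sends the compression of $\widetilde T_u$ to $\mathcal{V}'$ to the compression of $\widetilde T_u$ to $\mathcal{V}$.

The operator $\varrho$ has integral kernel $\sum_kb_k(z\cdot\bar w)^k$. Passing to $\sum_mZ_m\varrho Z_m^*$ multiplies this kernel by $\sum_k\kappa_k(z\cdot\bar w)^k$. Thus $\sum_mZ_m\varrho Z_m^*=\varrho'$.

Consider now the maps
\[
\Lambda_\xi(A)=\varrho^{\xi/2}\,\Psi\bigl((\varrho')^{-\xi/2}A(\varrho')^{-\xi/2}\bigr)\,\varrho^{\xi/2},\qquad0\le\operatorname{Re}\xi\le1.
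\]
If $\operatorname{Re}\xi=0$, then $\Lambda_\xi$ is a contraction for the operator norm. The map $\Lambda_1$ is completely positive and preserves the trace, so it is a contraction for the trace norm. The same holds whenever $\operatorname{Re}\xi=1$, since $\Lambda_\xi$ then differs from $\Lambda_1$ by unitary factors. By complex interpolation, $\Lambda_{1/q}$ is a contraction for $\|\cdot\|_q$. Applying this to $A=(\varrho')^{1/2q}\widetilde T_u(\varrho')^{1/2q}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Since $q>p$, the sequence $\pi_k\asymp(k+1)^{d-1-\delta q}$ is summable and $k\pi_k\to0$. By Proposition~\ref{pos}, we have $\pi^\theta=\kappa*\pi$ with $\kappa\ge0$, and necessarily $\sum\kappa_k=\sum\pi_k^\theta/\sum\pi_k$. Lemmas~\ref{GT} and~\ref{DPI}, together with (\ref{theta}), give
\[
Q(u)\ge\frac{\tr T^q}{\sum_k\pi_k}\;\sum_k(q-1)\int_0^1\pi_k^\theta\,d\theta,
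\]
with strict inequality unless $u$ is constant. Next,
\[
(q-1)\int_0^1\pi_k^\theta\,d\theta=\pi_k\,\frac{k+\lambda}\delta\left[1-\left(\frac{k+\lambda}{k+d}\right)^{q-1}\right]=\frac{(k+\lambda)\pi_k-(k+1)\pi_{k+1}}\delta.
\]
The sum over $k$ telescopes to $(\lambda/\delta)\sum_k\pi_k$.
\end{proof}

\section{Sharp Schatten bounds}\label{sharp}

\subsection{Statement of results}

For $q>p$, let
\[
C_q=\|T_1\|_q=\left[\sum_{k=0}^\infty\binom{k+d-1}{d-1}\left(\frac{(\lambda)_k}{(d)_k}\right)^q\right]^{1/q},\qquad C_\infty=1.
\]

\begin{theorem}\label{main}
Let $d\ge1$, $0<\lambda<d$, $p=d/(d-\lambda)$, and $p<q\le\infty$. For every $u\in L^p(S)$, the operator $T_u$ exists on $H(\mathbb{B}^d,\lambda)$ and satisfies
\[
\|T_u\|_q\le C_q\|u\|_p.
\]
For $q<\infty$, equality holds if and only if
\[
u(\zeta)=\frac c{|1-\zeta\cdot\bar w|^{2(d-\lambda)}}
\]
for some $c\in\mathbb{C}$ and $w\in\mathbb{B}^d$.
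\end{theorem}

The dual form of the theorem is a sharp Sobolev inequality for orthonormal systems.

\begin{corollary}\label{ortho}
Let $1\le s<d/\lambda$ and $1/s+1/q=1$. If the functions $f_j$ are orthonormal in $H(\mathbb{B}^d,\lambda)$ and $a_j\ge0$, then
\[
\Bigl\|\sum_ja_j|f_j|^2\Bigr\|_{L^{d/\lambda}(S)}\le C_q\Bigl(\sum_ja_j^s\Bigr)^{1/s}.
\]
The constant is attained.
\end{corollary}

We also obtain a bound for the operators (\ref{ball}) of \cite{CH}, valid for every $\lambda\in(0,d)$. For a measurable function $\phi$ on the ball, write $\phi_r(\zeta)=\phi(r\zeta)$ and
\[
\|\phi\|_*=\int_{\mathbb{B}^d}\|\phi_{|z|}\|_{L^p(S)}\,(1-|z|^2)^\lambda\,d\tau(z).
\]

\begin{corollary}\label{inside}
If $p<q\le\infty$ and $\|\phi\|_*<\infty$, then
\[
\|T^{\mathbb{B}}_\phi\|_q\le|c_\lambda|\,C_q\,\|\phi\|_*,
\]
and the constant cannot be improved.
\end{corollary}

\subsection{Discussion}

Neither exponent in Theorem~\ref{main} can be lowered. If $u\ge0$, then the compression of $T_u$ to $\mathcal{P}_k$ has trace $d_k\omega_k\|u\|_1$. Hence $\tr T_u^p\ge\|u\|_1^p\sum_kd_k\omega_k^p$, which is infinite unless $u=0$. Meanwhile, the operators $T_{J_w^\delta}$ are all unitarily equivalent to $T_1$, although $\|J_w^\delta\|_r\to0$ as $|w|\to1$ for every $r<p$.

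For $\lambda<d/2$ and $q=2$, we may compute the Hilbert--Schmidt norm from the reproducing kernel, and $C_2$ from Gauss's summation formula. The theorem then reads
\[
\int_S\int_S\frac{\overline{u(\zeta)}\,u(\eta)}{|1-\zeta\cdot\bar\eta|^{2\lambda}}\,d\sigma(\zeta)\,d\sigma(\eta)\le\frac{\Gamma(d)\,\Gamma(d-2\lambda)}{\Gamma(d-\lambda)^2}\,\|u\|_p^2.
\]
This is the inequality of \cite{FL1}, over its whole range of exponents; our proof does not rely on it. For another example, on the Drury--Arveson space in two variables the theorem says that
\[
\tr|T_u|^q\le\Bigl(\sum_{n\ge1}n^{1-q}\Bigr)\|u\|_2^q,\qquad q>2.
\]

The Euclidean ancestors of Theorem~\ref{main} and Corollary~\ref{ortho} are the inequalities of Cwikel \cite{Cw} and Lieb \cite{L2}, which do not come with sharp constants. The closest sharp results are those of Morpurgo \cite{Mo}, who used rearrangement to treat integer powers of conformally covariant operators on the round sphere. Rearrangement is not available here, since the kernel $(1-\zeta\cdot\bar\eta)^{-\lambda}$ is complex-valued, and our argument does not distinguish integer values of $q$. We do not address the best constant in the weak-type estimate at $q=p$.

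\subsection{Proofs}

We first show that a maximizer whose center of mass is at the origin must be constant. The use of the center of mass and the second variation is due to Frank and Lieb \cite{FL1}. We avoid the question of existence at the critical exponent by working with $r>p$, as Hang and Wang \cite{HW} do.

\begin{lemma}\label{second}
Let $p<q<\infty$ and $p\le r\le q$. Suppose that $u\ge0$, $\|u\|_r=1$, $T_u\in\mathcal{S}_q$, and
\[
\|T_v\|_q\le\|T_u\|_q\|v\|_r\qquad\text{for all }v\ge0\text{ in }L^r(S).
\]
If $\int_S\zeta\,u^r\,d\sigma=0$, then $u$ is constant.
\end{lemma}

\begin{proof}
Let $T=T_u$. Taking $v=u\circ\varphi_w$ and using Lemma~\ref{cov}, we find that
\begin{equation}\label{compare}
\tr T_{uJ_w^\delta}^q\le\tr T^q\cdot\left(\int_Su^rJ_w^d\,d\sigma\right)^{q/r}.
\end{equation}
Put $w=\varepsilon\eta$ with $\eta\in S$, and let $\mathbb{E}$ denote the average over $\eta$. Uniformly in $\zeta\in S$, we have
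\begin{equation}\label{J}
J_w=1+2\varepsilon\operatorname{Re}(\zeta\cdot\bar\eta)+O(\varepsilon^2),\qquad\mathbb{E}J_w^d=1,\qquad\mathbb{E}J_w^\delta=1-\frac{\delta\lambda}d\varepsilon^2+O(\varepsilon^4).
\end{equation}
The integral in (\ref{compare}) is $1+O(\varepsilon^2)$ by the center-of-mass condition, and its average is exactly $1$. The average of the right-hand side of (\ref{compare}) is therefore $(1+O(\varepsilon^4))\tr T^q$.

On the left-hand side, write $T_{uJ_w^\delta}=T+B$ and $B_{ij}=\langle e_i,Be_j\rangle_\lambda$, with the notation of Section~\ref{trace}. Note that $|B_{jj}|\le C\varepsilon t_j$. Let $P_n$ be the projection onto the span of $e_1,\dots,e_n$. Passing to a block-diagonal part does not increase a Schatten norm, so
\[
\tr(T+B)^q\ge\tr\bigl(P_n(T+B)P_n\bigr)^q+\sum_{j>n}(t_j+B_{jj})^q.
\]
In the last sum, we use the convexity of $x^q$. In the first term, we use the second-order Taylor expansion of $\tr(\cdot)^q$ at the positive definite matrix $P_nTP_n$ \cite[Sect.~V.3]{Bh}. For fixed $n$, this gives
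\[
\tr(T+B)^q\ge\tr T^q+q\sum_jt_j^{q-1}B_{jj}+\frac q2\sum_{i,j\le n}\Delta_{ij}|B_{ij}|^2+O(\varepsilon^3).
\]
From (\ref{J}) and the relations $\mathbb{E}\,\eta_l\bar\eta_{l'}=1/d$ or $0$ (according as $l=l'$ or not) and $\mathbb{E}\,\eta_l\eta_{l'}=0$, we compute that
\[
\mathbb{E}B_{jj}=t_j\Bigl(-\frac{\delta\lambda}d\varepsilon^2+O(\varepsilon^4)\Bigr),\qquad\mathbb{E}|B_{ij}|^2=\frac{\delta^2\varepsilon^2}d\,t_it_j(\nu_{ij}+\nu_{ji})+O(\varepsilon^3).
\]
The error term in the first formula does not depend on $j$. Comparing the coefficients of $\varepsilon^2$ in the average of (\ref{compare}) now yields
\[
\delta^2\sum_{i,j\le n}t_it_j\Delta_{ij}\nu_{ij}\le\delta\lambda\,\tr T^q.
\]
Letting $n\to\infty$, we obtain $Q(u)\le(\lambda/\delta)\tr T^q$. By Theorem~\ref{key}, $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $q<\infty$. Fix $r$ with $p<r\le q$, and let $u$ be a maximizer as in Lemma~\ref{exist}. Since $\|T_{u_w}\|_q=\|T_u\|_q$, we must have $\|u_w\|_r\ge1$. By (\ref{norms}), the function $w\mapsto\int u^rJ_w^{d-\delta r}\,d\sigma$ then has a minimum at $w=0$. Because $d-\delta r\ne0$, the vanishing of its gradient says that $\int\zeta u^r\,d\sigma=0$. Lemma~\ref{second} shows that $u=1$.

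We have proved that $\|T_v\|_q\le C_q\|v\|_r$ for all $v\ge0$ in $L^r$. For bounded $v$, we may let $r$ decrease to $p$. For a general $v\ge0$ in $L^p$, we apply the resulting bound to $\min(v,n)$, compress to the polynomials of a fixed degree, and let first $n$ and then the degree tend to infinity. Complex symbols are handled by (\ref{abs}). The case $q=\infty$ follows, since $C_q\to1$ as $q\to\infty$.

It remains to discuss equality for finite $q$. By Lemma~\ref{cov}, it holds for the multiples of $J_w^\delta$. Conversely, let $u\ge0$ be extremal, with $\|u\|_p=1$. The map
\[
w\mapsto\int_S\zeta\,u_w^p\,d\sigma=\int_S\varphi_w(\zeta)\,u^p\,d\sigma
\]
is continuous on $\mathbb{B}^d$. As $w\to\eta\in S$, we have $\varphi_w(\zeta)\to\eta$ for all $\zeta\ne\eta$, so the map extends continuously by the identity on $S$. By Brouwer's theorem, it vanishes at some $w\in\mathbb{B}^d$. Lemma~\ref{second} with $r=p$ gives $u_w=1$, that is, $u=J_w^\delta$.

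Finally, suppose that a nonzero complex $u$ is extremal. By (\ref{abs}), so is $|u|$. After applying an automorphism and rescaling, we may assume that $|u|=1$. Then $T_u=R^*uR$ with $R^*R=T_1$, so the singular values of $T_u$ are weakly majorized by those of $T_1$ (Horn's inequality \cite[Ch.~1]{Si}). Since $x^q$ is strictly increasing and strictly convex, equality of the $q$-norms forces the two sequences to coincide. In particular, $\|T_u\|_\infty=1$, and this norm is attained because $T_u$ is compact. But $\omega_k<1$ for $k\ge1$, so $R$ attains its norm only on the constants. Hence $|\int u\,d\sigma|=1$, and $u$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ortho}]
For $u\ge0$, H\"older's inequality gives
\[
\int_Su\sum_ja_j|f_j|^2\,d\sigma=\sum_ja_j\langle f_j,T_uf_j\rangle_\lambda\le\|T_u\|_q\Bigl(\sum_ja_j^s\Bigr)^{1/s}.
\]
The exponent conjugate to $p$ is $d/\lambda$, so the inequality follows from Theorem~\ref{main}. For $s>1$, equality holds for the normalized monomials, with weight $\omega_k^{q-1}$ in degree $k$. For $s=1$, it holds for the single function $1$.
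\end{proof}

\begin{proof}[Proof of Corollary \ref{inside}]
In polar coordinates, (\ref{ball}) becomes
\[
T^{\mathbb{B}}_\phi=c_\lambda\int_{\mathbb{B}^d}|z|^N\,T_{\phi_{|z|}}\,|z|^N\,(1-|z|^2)^\lambda\,d\tau(z).
\]
Since $|z|^N$ is a contraction, the bound follows from Theorem~\ref{main}. Suppose now that $\phi\ge0$ is radial and supported in $\{|z|\ge r\}$. Then $T^{\mathbb{B}}_\phi$ acts on $\mathcal{P}_k$ as a scalar of modulus at least $|c_\lambda|\,\|\phi\|_*\,r^{2k}\omega_k$. Letting $r\to1$ shows that the constant is sharp.
\end{proof}

\begin{thebibliography}{BEY}

\bibitem[Ar]{Ar} H. Araki, On an inequality of Lieb and Thirring, \emph{Lett. Math. Phys.} \textbf{19} (1990), 167--170.

\bibitem[Be]{Be} S. Beigi, Sandwiched R\'enyi divergence satisfies data processing inequality, \emph{J. Math. Phys.} \textbf{54} (2013), 122202.

\bibitem[Bh]{Bh} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

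\bibitem[BEY]{BEY} H. Bommier-Hato, M. Engli\v{s}, and E.-H. Youssfi, Analytic continuation of Toeplitz operators, \emph{J. Geom. Anal.} \textbf{25} (2015), 2323--2359.

\bibitem[Bu]{Bu} J. Burbea, Sharp inequalities for holomorphic functions, \emph{Illinois J. Math.} \textbf{31} (1987), 248--264.

\bibitem[CH]{CH} K. Chailuek and B. C. Hall, Toeplitz operators on generalized Bergman spaces, \emph{Integral Equations Operator Theory} \textbf{66} (2010), 53--77.

\bibitem[Cw]{Cw} M. Cwikel, Weak type estimates for singular values and the number of bound states of Schr\"odinger operators, \emph{Ann. of Math.} \textbf{106} (1977), 93--100.

\bibitem[FL1]{FL1} R. L. Frank and E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, \emph{Ann. of Math.} \textbf{176} (2012), 349--381.

\bibitem[FL2]{FL2} R. L. Frank and E. H. Lieb, Monotonicity of a relative R\'enyi entropy, \emph{J. Math. Phys.} \textbf{54} (2013), 122201.

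\bibitem[HW]{HW} F. Hang and X. Wang, A simpler proof of Frank and Lieb's sharp inequality on the Heisenberg group, arXiv:2211.10301.

\bibitem[Ka]{Ka} D. Kalaj, The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type, arXiv:2607.20055.

\bibitem[Ku]{Ku} A. Kulikov, Functionals with extrema at reproducing kernels, \emph{Geom. Funct. Anal.} \textbf{32} (2022), 938--949.

\bibitem[L1]{L1} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, \emph{Ann. of Math.} \textbf{118} (1983), 349--374.

\bibitem[L2]{L2} E. H. Lieb, An $L^p$ bound for the Riesz and Bessel potentials of orthonormal functions, \emph{J. Funct. Anal.} \textbf{51} (1983), 159--165.

\bibitem[Ll]{Ll} A. Llinares, Contractive inequalities between Dirichlet and Hardy spaces, \emph{Rev. Mat. Iberoam.} \textbf{40} (2024), 389--398.

\bibitem[Mo]{Mo} C. Morpurgo, Sharp inequalities for functional integrals and traces of conformally invariant operators, \emph{Duke Math. J.} \textbf{114} (2002), 477--553.

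\bibitem[Ru]{Ru} W. Rudin, \emph{Function Theory in the Unit Ball of $\mathbb{C}^n$}, Springer, 1980.

\bibitem[Si]{Si} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., Amer. Math. Soc., 2005.

\end{thebibliography}

\end{document}
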